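\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=22mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\zo}{\{0,1\}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}

\title{Deterministic reconstruction with polylogarithmic overhead,\\
language compression, and time-bounded Kolmogorov complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A reconstructive generator maps an $n$-bit string $x$ and a short seed to $m$ bits. With any test
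that tells these bits from random ones, $x$ can be recovered from a description of length
$m+\Delta$, where $\Delta$ is called the overhead. For deterministic polynomial-time recovery, the
smallest known overhead was about $\sqrt m\log n$. We show that $O(\log^3 n)$ suffices. The usual
argument stores a long string of random bits in the description, and we make this string carry
information about~$x$.

We derive two consequences, both without any derandomization assumption. First, given a membership
oracle for a set of at most $2^k$ strings of length $n$, every member has a code of length $k+1$
that is decoded deterministically in time $2^{n-k+O(\log^3 n)}$. This time is optimal up to the
quasi-polynomial factor. Second, an errorless average-case algorithm for time-bounded Kolmogorov
complexity yields a worst-case approximation with additive error $O(\log^3 n)$. The error in
Hirahara's reduction is $\widetilde O(\sqrt n)$.
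\end{abstract}

\section{Introduction}

A string that fails a statistical test ought to be compressible. Without time bounds this is
immediate: a member of a decidable set with $2^k$ elements is described by its $k$-bit index. With
time bounds, the main tool is the generator of Nisan, Wigderson and Trevisan~\cite{NW94,Tre01},
whose security proof turns a test into a short program. That proof is probabilistic, and a
deterministic program has to store the random bits it consumes. So far, this has cost either a
factor $2$ in the length or an additive term of about its square root. The square root appears in
the work of Buhrman, Lee and van Melkebeek on language compression~\cite{BLvM05}, and in Hirahara's
worst-case to average-case reduction within NP~\cite{Hir18}. Later work avoided it by allowing
probabilistic programs, or by making assumptions that imply derandomization.

We show that the square root is not needed. We first state the result for generators, and then its
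consequences for language compression and for average-case complexity. Logarithms are binary, and
$[m]=\{1,\dots,m\}$.

\subsection*{Deterministic reconstruction}

A \emph{generator} is a function $G\colon\zo^n\times\zo^d\to\zo^m$, whose second argument is the
\emph{seed}. A \emph{test} is an arbitrary function $T\colon\zo^d\times\zo^m\to\zo$.

\begin{definition}\label{def:rec}
A test $T$ \emph{$\varepsilon$-distinguishes} $x$ if, for uniformly random $s$ and $u$,
\[
 \Pr[T(s,G(x,s))=1]-\Pr[T(s,u)=1]\;\ge\;\varepsilon .
\]
An \emph{$\varepsilon$-reconstruction with overhead $\Delta$} is a deterministic oracle algorithm
$R$ with the following property: whenever $T$ $\varepsilon$-distinguishes $x$, there is a string
$p$ of length $m+\Delta$ with $R^T(p)=x$.
\end{definition}

\noindent
The string $p$ is all that $R$ knows about $x$. In particular, any random bits that $R$ needs are
charged to~$p$. Our main result is the following.

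\begin{theorem}\label{th:main}
Let $1\le m\le n$, $0<\varepsilon\le 1/2$ and $\lambda=\lceil\log(n/\varepsilon)\rceil$. There is a
generator $G$ with seed length $d=O(\lambda^2\log(2m))$ that is $\F_2$-linear in $x$ for each seed,
and has an $\varepsilon$-reconstruction $R$ with overhead $d+O(\lambda)$. Given $n$, $m$ and
$\lambda$, both $G$ and $R$ run in time $\poly(n/\varepsilon)$.

Moreover, a probabilistic algorithm, given $x$ and no oracle, outputs in time $\poly(n/\varepsilon)$
a string $p$ of length $m+d+O(\lambda)$, such that for every $T$ that $\varepsilon$-distinguishes
$x$ we have $\Pr[R^T(p)=x]\ge(\varepsilon/n)^{O(1)}$.
\end{theorem}

\noindent
Thus for $\varepsilon\ge1/\poly(n)$ the overhead is $O(\log^3n)$. With access to $T$, a correct
description is found in expected polynomial time, by sampling $p$ until $R^T(p)=x$.

\begin{remark*}
The term $m$ cannot be improved. If $T$ accepts exactly the pairs $(s,G(x,s))$ with $x$ in some set
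of size $2^{m-1}$, then $T$ $\tfrac12$-distinguishes every member of this set.
\end{remark*}

\subsection*{Language compression}

In the language compression problem, a compressor and a decompressor both have a membership oracle
for a set $A\subseteq\zo^n$ of size at most $2^k$. The aim is to give \emph{every} member of $A$ a
code of about $k$ bits. Listing $A$ achieves this in time about $2^n$. Random sampling finds a
member of a set of size $2^k$ in about $2^{n-k}$ trials, so it is natural to ask for this running
time. For sets of density $1/\poly(n)$, Goldberg and Sipser~\cite{GS91} obtained polynomial time,
with a probabilistic decompressor. We require a deterministic one.

\begin{definition}\label{def:scheme}
An \emph{$(n,k)$-scheme} with code length $L$ consists of two oracle algorithms, a probabilistic
compressor $\mathcal C$ and a deterministic decompressor $\mathcal D$. For every $A\subseteq\zo^n$
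with $|A|\le2^k$ and every $x\in A$, with probability~$1$, $\mathcal C^A(x)$ is an $L$-bit string
$p$ with $\mathcal D^A(p)=x$. The \emph{time} of the scheme bounds the expected running time of
$\mathcal C$ and the worst-case running time of~$\mathcal D$.
\end{definition}

\noindent
Our schemes are uniform: the algorithms receive $n$ and $k$ as inputs, where $0\le k\le n$ and
$n\ge2$.

\begin{theorem}\label{th:optimal}
There are $(n,k)$-schemes with code length $k+1$ and time $2^{\,n-k+O(\log^3n)}$.
\end{theorem}

\noindent
The quasi-polynomial factor can be moved from the time to the number of codes.

\begin{proposition}\label{prop:fast}
There are $(n,k)$-schemes with code length $k+O(\log^3n)$ and time $2^{n-k}\poly(n)$.
\end{proposition}

\noindent
Fix a universal machine that simulates every other machine with polynomial slowdown. Let $\C^t(x)$
be the length of a shortest program that prints $x$ within $t$ steps. Adding $n$ and $k$ to the code
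in Theorem~\ref{th:optimal} gives a time-bounded version of the principle that tests compress.

\begin{corollary}
Let $A$ be decidable in polynomial time. If $A$ contains at most a fraction $2^{-j}$ of the $n$-bit
strings, then each of these members $x$ satisfies $\C^t(x)\le n-j+O(\log n)$, where
$t=2^{\,j+O(\log^3n)}$.
\end{corollary}

\noindent
The following simple bounds show that the factor $2^{n-k}$ is necessary, and that the compressor
cannot be made deterministic as well.

\begin{proposition}\label{prop:lower}
In every $(n,k)$-scheme with code length $L<n$ and $k\ge1$:
\begin{itemize}[leftmargin=*]
\item the decompressor makes at least $2^{n-L}-1$ queries in the worst case,
\item if the compressor is deterministic, it makes at least $2^{k-1}$ queries in the worst case.
\end{itemize}
\end{proposition}

\subsection*{From the average case to the worst case}

Let $g$ be a nondecreasing function with $g\ge1$, for example $g=1$. The problem $\mathrm{MINKT}_g$
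asks, on input $(u,1^t)$, whether $\C^t(u)<|u|-g(|u|)$. It is in NP when $g$ is efficiently
computable. An \emph{errorless heuristic} for it is a deterministic polynomial-time algorithm that
answers \emph{yes}, \emph{no} or \emph{fail}. It never gives a wrong answer, and for all $m$ and $t$
it fails on at most a third of the strings $u\in\zo^m$.

Hirahara~\cite{Hir18} proved that such a heuristic can be used to compress every string, to within
an additive term that is roughly the square root of its complexity. We make this term
polylogarithmic.

\begin{theorem}\label{th:minkt}
Assume that $\mathrm{MINKT}_g$ has an errorless heuristic. Then there are a polynomial $P$ and a
zero-error probabilistic algorithm that, on every input $(x,1^t)$ with $|x|=n\ge2$, runs in expected
polynomial time and outputs a program of length at most
\[
 \C^t(x)+g(n)+O(\log^3n)
\]
that prints $x$ within $P(n+t)$ steps.
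\end{theorem}

\noindent
In particular, for $g(n)=O(\log^3n)$, the promise problem of separating $\C^t(x)\le k$ from
$\C^{P(n+t)}(x)>k+O(\log^3n)$ is then solvable with zero error in expected polynomial time.

\subsection*{Related works and comparison with our results}

The generator in Theorem~\ref{th:main} is not new. It is Trevisan's construction~\cite{Tre01} with
the weak designs of Raz, Reingold and Vadhan~\cite{RRV02}, up to the choice of constants. What is
new is the reconstruction. The standard one uses $m+O(\log^3n)$ bits that depend on $x$, together
with up to $m$ random bits. Storing the random bits gives descriptions of length $2m+O(\log^3n)$,
see~\cite{Hir20c}. Buhrman, Lee and van Melkebeek~\cite{BLvM05} balanced the seed length against
the quality of the design, and obtained $m+O((\sqrt m+\log n)\log n)$. The same bound underlies
\cite{Hir18}. To our knowledge, it had not been improved for deterministic reconstruction.

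\smallskip
Language compression has been studied for several kinds of programs. Polynomial-time programs that
only have to \emph{recognize} $x$ need length $2k+O(\log n)$, and the factor $2$ is
necessary~\cite{BFL01,BLM00}. For programs that \emph{print} $x$, the results of~\cite{BLvM05} give
the square-root overhead with nondeterminism, and overhead $O(\log^3n)$ with nondeterminism and
randomness together. For density $1/\poly(n)$, Goldberg and Sipser~\cite{GS91} reach length
$k+O(\log n)$ with probabilistic algorithms. Hirahara, Lu and Nanashima~\cite{HLN24} develop this
method for more general sources, again with probabilistic decompression. Trevisan, Vadhan and
Zuckerman~\cite{TVZ05} make both algorithms deterministic and reach $k+\poly(\log(n-k))$, but only
on average over $A$. Theorem~\ref{th:optimal} has a deterministic decompressor and a guarantee for
every string. With the earlier reconstruction, our proof would only give time
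$2^{\,n-k+\widetilde O(\sqrt n)}$. We do not reach polynomial time for density $1/\poly(n)$.

\smallskip
The error in Hirahara's theorem is $O(\sqrt{\C^t(x)}\log n+\log^2n)$. It was later reduced to a
logarithmic term under the stronger assumption that \emph{all} of NP is easy on
average~\cite{Hir20a,Hir20b}. That assumption yields a pseudorandom generator~\cite{BFP05}, which
supplies the random bits of the reconstruction. Logarithmic error is also known when $\C^t$ is
replaced by a probabilistic variant~\cite{GKLO22}. Theorem~\ref{th:minkt} concerns ordinary
deterministic programs and assumes only a heuristic for MINKT itself.

\smallskip
Some ideas in our proofs come from elsewhere. Writing a random position of a codeword next to the
symbol at that position, as we do in Section~\ref{s:main}, is the idea of Hirahara's direct product
generator~\cite{Hir20a}. The dichotomy that a string either serves as randomness or can be
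compressed is familiar from catalytic computation~\cite{CLMP25}. In Section~\ref{s:lc} we use the
division into strings with a light fingerprint and deficient strings from Bauwens and
Zimand~\cite{BZ19}, who treat the deficient strings recursively. Expanders were used for compression
in~\cite{TVZ05}, and the cyclic distribution of tokens over the edges of a graph is a standard load
balancing step, see~\cite{RSW98}.

\section{Deterministic reconstruction: Proof of Theorem~\ref{th:main}}\label{s:main}

We first collect three standard tools and review the usual reconstruction, which wastes some bits.
We then show how to store those bits at no cost. Throughout this section,
\[
 q=2^{21\lambda},\qquad \ell=42\lambda,\qquad \delta=2^{-\lambda},\qquad
 \eta=2^{-2\lambda},\qquad \gamma=2^{-3\lambda-1}.
\]
Note that $n\le2^{\lambda-1}$, $\delta\le\varepsilon/m$ and $\gamma\le\delta/8$. We repeatedly use
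the following form of Markov's inequality, for $\theta>0$:
\begin{equation}\label{e:markov}
 X\le1\ \text{ and }\ \Ex X\ge2\theta\quad\Longrightarrow\quad\Pr[X\ge\theta]\ge\theta .
\end{equation}

\subsection*{Codes, shifts and designs}

Identify $\F_q$ linearly with $\zo^{21\lambda}$, and $z\in\zo^\ell$ with a pair
$(\xi,\zeta)\in\F_q^2$. For a string $w$ of length at most $n$, let $P_w$ be the polynomial whose
coefficients are the bits of $w$. Define
\[
 E(w,z)=\text{the first $\lambda$ bits of }\zeta P_w(\xi),
 \qquad
 \chi_{w,c}(z)=(-1)^{\langle c,E(w,z)\rangle}\quad\text{for }c\in\zo^\lambda .
\]
For $c\ne0$, the map $w\mapsto\chi_{w,c}$ is a Reed--Solomon code concatenated with the Hadamard
code, and it can be list decoded.

\begin{lemma}\label{lem:code}
Given a length $L\le n$, a nonzero $c\in\zo^\lambda$, and a function $W\colon\zo^\ell\to[-1,1]$
whose values are multiples of $2^{-\lambda}$, one can compute deterministically in time
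$2^{O(\lambda)}$ a list that contains every $w\in\zo^L$ with
$\bigl|\Ex_z W(z)\chi_{w,c}(z)\bigr|\ge\gamma$.
\end{lemma}

\noindent
The position of $w$ in this list takes $O(\lambda)$ bits. The next lemma is the small-bias
construction of~\cite{AGHP92}, viewed as an expander.

\begin{lemma}\label{lem:shift}
Let $L\ge1$ and let $Q\ge2$ be a power of two. There is a map $\mu\colon\F_Q^2\to\zo^L$, computable
in time $\poly(L,Q)$, such that for every $f\colon\zo^L\to\mathbb R$, the function
$\bar f(y)=\Ex_z f(y\oplus\mu(z))$ satisfies
\[
 \Ex_y\bigl(\bar f(y)-\Ex f\bigr)^2\;\le\;(L/Q)^2\,\Ex f^2 .
\]
\end{lemma}

\noindent
The last tool is the weak design of~\cite{RRV02}, with adjusted constants.

\begin{lemma}\label{lem:design}
For some $d=O(\ell^2\log(2m))$, one can compute in time $\poly(m,\ell)$ sets
$S_1,\dots,S_m\subseteq[d]$ of size $\ell$ such that, for all $i$,
\[
 e_i\;:=\;\sum_{j<i}\bigl(2^{|S_i\cap S_j|}-1\bigr)\;\le\;\frac{m-i}{43}.
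\]
\end{lemma}

\noindent
The three lemmas are proved in Appendices~\ref{a:code} and~\ref{a:design}.

\subsection*{The standard reconstruction}

Let $\hat x(z)$ be the first bit of $E(x,z)$. The generator is
\[
 G(x,s)=\hat x(s|_{S_1})\cdots\hat x(s|_{S_m}),
\]
which is linear in $x$. For the rest of the section, fix $x$ and a test $T$ that
$\varepsilon$-distinguishes it.

Let $i\in[m]$, and let $s'$ be an assignment to the seed positions outside $S_i$. For
$z\in\zo^\ell$, let $s[z]$ be the seed that extends $s'$ and equals $z$ on $S_i$. Let $u(z)$ consist
of the first $i-1$ bits of $G(x,s[z])$. The $j$-th bit of $u(z)$ depends on only $|S_i\cap S_j|$
bits of $z$. Hence the whole function $u$ is given by $i-1$ truth tables. Their concatenation is a
string $w$, the \emph{tables}, of length
\[
 |w|=(i-1)+e_i\le n .
\]
We call $e_i$ the \emph{excess}. A \emph{filler} is a string $r$ of length $m-i$. Define
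\[
 V(z,r)=T\bigl(s[z],\,u(z)\,0\,r\bigr)-T\bigl(s[z],\,u(z)\,1\,r\bigr),
 \qquad
 a(r)=\Ex_z\,(-1)^{\hat x(z)}V(z,r).
\]
Both quantities lie in $[-1,1]$. For a shorter string $\pi$, let $a(\pi)$ be the average of $a(r)$
over the fillers $r$ that begin with $\pi$. Let $\Lambda$ be the empty string.

\begin{lemma}\label{lem:hybrid}
For some $i$, at least a fraction $\delta$ of the assignments $s'$ satisfy $a(\Lambda)\ge\delta$.
\end{lemma}

\begin{proof}
Let $p_i$ be the probability that $T$ accepts a random seed $s$, together with the first $i$ bits of
$G(x,s)$ followed by $m-i$ random bits. Since $p_m-p_0\ge\varepsilon$, some $i$ has
$p_i-p_{i-1}\ge\delta$. Now $(-1)^{\hat x(z)}V(z,r)$ is the value of $T$ with the correct $i$-th
bit, minus its value with that bit flipped. Therefore $\Ex_{s'}a(\Lambda)=2(p_i-p_{i-1})\ge2\delta$,
and \eqref{e:markov} applies.
\end{proof}

\noindent
Fix such $i$ and $s'$. Call a filler $r$ \emph{good} if $a(r)\ge\gamma$. Given the tables and a good
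filler, we can compute the function $z\mapsto V(z,r)$. Lemma~\ref{lem:code}, with $c=10\cdots0$,
then gives a list that contains $x$. In other words:
\begin{equation}\label{e:first}\tag{*}
 \text{$x$ can be computed from $i$, $s'$, $w$, a good filler, and $O(\lambda)$ further bits.}
\end{equation}
Written side by side, $w$ and $r$ take $m-1+e_i$ bits. The excess may be linear in $m$, and this is
the loss that we have to remove.

\subsection*{Storing the excess in the filler}

We try to write $e_i$ bits of $w$ into the filler, masked by random symbols of the encoding of $w$.
If the filler can be kept good, we are done. Otherwise the test reacts to these symbols, and so it
can be used to list decode $w$ itself.

Two facts make this second decoding cheap. It needs only one value $u(z)$, which has $i-1$ bits,
rather than all the tables. It also needs no design, because the position of each symbol is written
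next to it in the filler. Finally, we stop writing just before the damage occurs, so the filler can
still be completed to a good one.

\medskip
We turn to the details. Let $J=\lfloor e_i/\lambda\rfloor$, and split
\[
 w=w_1\cdots w_J\,w_*,\qquad |w_1|=\dots=|w_J|=\lambda,\qquad |w_*|<i-1+\lambda .
\]
Write $w_{>t}=w_{t+1}\cdots w_Jw_*$. For $t\in[J]$ and $\sigma\in\zo^\ell$, let
\[
 b_t(\sigma)=w_t\oplus E(w_{>t},\sigma).
\]
Choose $\sigma_1,\dots,\sigma_J$ independently and uniformly, and for $0\le t\le J$ put
\[
 \pi_t=\sigma_1\,b_1(\sigma_1)\;\cdots\;\sigma_t\,b_t(\sigma_t).
\]
The length of $\pi_t$ is $43\lambda t\le43e_i\le m-i$, so $\pi_t$ fits in a filler. Computing
$w_t,w_{t-1},\dots,w_1$ in this order shows that
\begin{equation}\label{e:back}\tag{**}
 \text{$w$ can be computed from $\pi_t$ and $w_{>t}$.}
\end{equation}
For $t<J$, say that $\pi_t$ is \emph{stuck} if
\[
 \Ex_\sigma\,a\bigl(\pi_t\,\sigma\,b_{t+1}(\sigma)\bigr)\;<\;a(\pi_t)-\eta .
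\]
Let $\tau$ be the first $t$ for which $\pi_t$ is stuck, and let $\tau=J$ if there is none.

\begin{lemma}\label{lem:stop}
With probability at least $\delta/4$ over $\sigma_1,\dots,\sigma_J$, at least a fraction $\gamma$ of
the fillers that begin with $\pi_\tau$ are good.
\end{lemma}

\begin{proof}
The event $\tau>t$ depends only on $\sigma_1,\dots,\sigma_t$. When it holds, the conditional
expectation of $a(\pi_{t+1})-a(\pi_t)$ is at least $-\eta$. Summing over $t<J$ and using
$J\le n\le2^{\lambda-1}$, we get
\[
 \Ex a(\pi_\tau)\;\ge\;a(\Lambda)-J\eta\;\ge\;\delta/2 .
\]
By \eqref{e:markov}, $a(\pi_\tau)\ge\delta/4$ with probability at least $\delta/4$. In that case,
again by \eqref{e:markov}, at least a fraction $\delta/8\ge\gamma$ of the extensions $r$ of
$\pi_\tau$ have $a(r)\ge\delta/8\ge\gamma$.
\end{proof}

\noindent
It remains to exploit a stuck prefix $\pi=\pi_t$. Write the fillers that begin with $\pi$ as
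$\pi\,\sigma\,b\,\rho$, where $|\sigma|=\ell$ and $|b|=\lambda$. For $z\in\zo^\ell$ and
$c\in\zo^\lambda$, define
\[
 W_{z,c,\rho}(\sigma)=\Ex_b\,(-1)^{\langle c,b\rangle}\,V(z,\pi\,\sigma\,b\,\rho).
\]
This function can be computed with oracle $T$ from $i$, $s'$, $z$, $u(z)$, $c$, $\pi$ and $\rho$.
\emph{No other part of the tables is used.}

\begin{lemma}\label{lem:stuck}
If $\pi_t$ is stuck, there are $z$ and $c\ne0$ such that at least a fraction $\gamma$ of the strings
$\rho$ satisfy
\begin{equation}\label{e:corr}
 \Bigl|\Ex_\sigma\,W_{z,c,\rho}(\sigma)\,\chi_{w_{>t+1},\,c}(\sigma)\Bigr|\;\ge\;\gamma .
\end{equation}
\end{lemma}

\begin{proof}
Let $X_{z,c}(\rho)\in[0,1]$ be the left-hand side of \eqref{e:corr}. We have
$a(\pi)=\Ex_{\sigma,b,\rho}a(\pi\sigma b\rho)$, and the sign $(-1)^{\hat x(z)}$ in the definition of
$a$ depends only on $z$. Since $\pi$ is stuck, the triangle inequality gives
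\[
 \eta\;<\;\Ex_{z,\rho}\,\Bigl|\Ex_\sigma\Bigl[V\bigl(z,\pi\,\sigma\,b_{t+1}(\sigma)\,\rho\bigr)
   -\Ex_bV(z,\pi\,\sigma\,b\,\rho)\Bigr]\Bigr| .
\]
By Fourier expansion in the variable $b$, the term in square brackets equals
\[
 \sum_{c\ne0}W_{z,c,\rho}(\sigma)\,(-1)^{\langle c,\,b_{t+1}(\sigma)\rangle}
 \;=\;\sum_{c\ne0}(-1)^{\langle c,\,w_{t+1}\rangle}\,W_{z,c,\rho}(\sigma)\,\chi_{w_{>t+1},\,c}(\sigma).
\]
Hence $\eta<\Ex_z\sum_{c\ne0}\Ex_\rho X_{z,c}(\rho)$. So some $z$ and some $c\ne0$ have
$\Ex_\rho X_{z,c}(\rho)>\eta2^{-\lambda}=2\gamma$, and \eqref{e:markov} applies.
\end{proof}

\noindent
We now need two completions of $\pi$: a good one, and one whose part $\rho$ satisfies
\eqref{e:corr}. These requirements may be incompatible, and there is room for only one completion. We
therefore obtain the second from the first by a shift that has a short name.

\begin{lemma}\label{lem:two}
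Let $1\le L\le n$, and let $Y_1,Y_2\subseteq\zo^L$ both have density at least $\gamma$. Let $\mu$ be
the map of Lemma~\ref{lem:shift} for $Q=q$. For uniformly random $y\in\zo^L$ and $\nu\in\zo^\ell$,
\[
 \Pr[\,y\in Y_1\text{ and }y\oplus\mu(\nu)\in Y_2\,]\;\ge\;\gamma^2/2 .
\]
\end{lemma}

\begin{proof}
Let $\beta\ge\gamma$ be the geometric mean of the two densities, and let $f$ be the indicator of
$Y_2$. The probability equals $\Ex_y[1_{Y_1}(y)\bar f(y)]$. By Lemma~\ref{lem:shift} and the
Cauchy--Schwarz inequality, it is at least $\beta^2-\beta L/q$. Since $L/q\le\gamma/2$, this is at
least $\gamma^2/2$.
\end{proof}

\subsection*{The description and the algorithm}

\begin{proof}[Proof of Theorem~\ref{th:main}]
A description consists of the following fields:
\begin{itemize}[leftmargin=*,itemsep=2pt]
\item the numbers $i$ and $t$, where $0\le t\le J$, and the assignment $s'$;
\item a filler $r=\pi_t\,y$, which has $m-i$ bits;
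\item a \emph{plain field} of $i-1+\lambda$ bits, which holds $w_*$ (padded) if $t=J$, and holds
      $u(z)\,w_{t+1}$ if $t<J$;
\item the \emph{short fields} $z,\nu\in\zo^\ell$, $c\in\zo^\lambda$, and two list positions of
      $O(\lambda)$ bits each.
\end{itemize}
The total length is $m+d+O(\lambda)$, and we pad all descriptions to the same length. The design and
$i$ determine $J$, $|w|$, and the boundaries of all fields.

\medskip\noindent
\emph{The algorithm $R$.}
\begin{enumerate}[leftmargin=*,itemsep=2pt]
\item If $t=J$, read $w_{>t}=w_*$ from the plain field.
\item If $t<J$, let $\rho$ be the string $y\oplus\mu(\nu)$ without its first $43\lambda$ bits.
      Compute $W_{z,c,\rho}$, using $u(z)$ from the plain field. Apply Lemma~\ref{lem:code}, and
      take $w_{>t+1}$ from the first list position. Prepend $w_{t+1}$ from the plain field to
      obtain~$w_{>t}$.
\item Compute $w$ from $\pi_t$ and $w_{>t}$, as in \eqref{e:back}.
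\item Compute $x$ from $w$, the filler $r$ and the second list position, as in \eqref{e:first}.
\end{enumerate}
Every step is deterministic and takes time $2^{O(\lambda)}=\poly(n/\varepsilon)$. On malformed
descriptions, $R$ halts with an arbitrary output.

\medskip\noindent
\emph{The sampler.} On input $x$, choose $i$, $s'$, $\sigma_1,\dots,\sigma_J$, $t$, $y$ and the
short fields at random. Compute $w$, $\pi_t$ and the plain field from them, and output the
description. This does not involve $T$.

We show that $R^T$ returns $x$ on this description with probability $2^{-O(\lambda)}$. This proves
both parts of the theorem. With probability at least $2^{-\lambda}\delta$, the pair $(i,s')$ is as
in Lemma~\ref{lem:hybrid}. Given this, with probability at least $2^{-\lambda}\delta/4$, the event
of Lemma~\ref{lem:stop} holds and $t=\tau$. Condition on all of this. Then the set
\[
 Y_1=\{y:\pi_t\,y\text{ is good}\}
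\]
has density at least $\gamma$.

If $t=J$, Steps 1 and 3 produce the true tables, and $y\in Y_1$ with probability at least $\gamma$.

If $t<J$, then $\pi_t$ is stuck. With probability at least $2^{-\ell-\lambda}$, the pair $(z,c)$ is
as in Lemma~\ref{lem:stuck}. Let $Y_2$ be the set of strings of length $|y|$ that satisfy
\eqref{e:corr} after their first $43\lambda$ bits are removed. It has density at least $\gamma$. By
Lemma~\ref{lem:two}, with probability at least $\gamma^2/2$ we have both $y\in Y_1$ and
$y\oplus\mu(\nu)\in Y_2$. Then the list in Step 2 contains $w_{>t+1}$. The first list position is
correct with probability $2^{-O(\lambda)}$, and then Step 3 produces the true tables.

In both cases $R$ reaches Step 4 with the true tables and a good filler. So its list contains $x$,
and the second list position is correct with probability $2^{-O(\lambda)}$.
\end{proof}

\noindent
From now on we use Theorem~\ref{th:main} with $\varepsilon=1/16$. Let $h=h(n)=O(\log^3n)$ be an
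easily computable integer with $h\ge\log n$ that bounds both the seed length and the overhead, for
all $m\le n$. We pad descriptions to length exactly $m+h$.

\section{Optimal language compression: Proof of Theorem~\ref{th:optimal}}\label{s:lc}

Call a seed $s$ \emph{regular} if the linear map $G(\cdot,s)$ is onto. For a regular seed, each
\emph{fiber} $\{x:G(x,s)=u\}$ is an affine space with $2^{n-m}$ elements. Its members in $A$ can
therefore be listed in time $2^{n-m}\poly(n)$.

\begin{lemma}\label{lem:regular}
If $m+h<n$, then more than $7/8$ of the seeds are regular.
\end{lemma}

\begin{proof}
Let $\beta$ be the fraction of seeds that are not regular. Let $T(s,u)=1$ if $s$ is not regular and
$u$ is in the image of $G(\cdot,s)$. For every $x$, this test accepts $(s,G(x,s))$ with probability
$\beta$. It accepts a random pair with probability at most $\beta/2$. If $\beta\ge1/8$, all $2^n$
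strings would have descriptions of length $m+h<n$ relative to this one test, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fast}]
We obtain code length $k+h+1$. If this is at least $n$, the code is $x$ itself, padded. Otherwise
let $m=k+1$. Let $T(s,u)=1$ if $s$ is regular and the fiber of $u$ meets $A$. For $x\in A$, the test
accepts $(s,G(x,s))$ with probability more than $7/8$. It accepts a random pair with probability at
most $|A|/2^m\le1/2$. The decompressor is $R^T$, and each query to $T$ takes time $2^{n-k}\poly(n)$.
The compressor samples descriptions until one of them is decompressed to $x$. In expectation this
takes $\poly(n)$ trials.
\end{proof}

\noindent
To remove the remaining $h$ bits, we divide $A$ into three parts. Two of them are so small that they
can afford the overhead. The third is coded by a nearly balanced hash table.

\begin{proof}[Proof of Theorem~\ref{th:optimal}]
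If $k=O(\log^3n)$, we list $A$ within the allowed time and use the index of $x$ as its code. So we
may assume that $k$ exceeds any fixed multiple of $h$. In particular, all lengths below are
positive.

\medskip\noindent
\emph{Step 1: reduction to a dense set.}
Let $m=k-h-2$, so that Lemma~\ref{lem:regular} applies. A fiber of a regular seed is \emph{heavy} if
it contains more than $2^{h+4}$ members of $A$, and \emph{light} otherwise. For each regular seed,
at most a quarter of the $2^m$ fibers are heavy. Call $x\in A$ \emph{deficient} if its fiber is
heavy for every regular seed.

Consider the test that accepts $(s,u)$ when $s$ is regular and the fiber of $u$ is heavy. It
$\tfrac58$-distinguishes every deficient string. Hence these strings have descriptions of length
$m+h=k-2$.

For any other $x\in A$, let $s$ be the first regular seed for which the fiber of $x$ is light. Let
$\varphi(x)$ consist of $s$ (padded to $h$ bits), $G(x,s)$, and the index of $x$ among the members
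of $A$ in its fiber ($h+4$ bits). The map $\varphi$ is injective, and its values have length
$n_1=k+\kappa$, where $\kappa=h+2$. Let $B$ be its image, so $|B|\le2^k$.

Inspecting at most $2^h$ fibers decides whether $x$ is deficient, and computes $\varphi(x)$ if it is
not. To test membership in $B$ and to invert $\varphi$, we list the named fiber, select the named
element, and recompute its value under $\varphi$. Each of these operations takes time
$2^{\,n-k+O(h)}$.

\medskip\noindent
\emph{Step 2: balancing.}
Let $h_1=h(n_1)=O(\log^3n)$. Let $Q$ be the least power of two with $Q\ge n_12^{\kappa+h_1+4}$, and
put
\[
 M=4Q^2,\qquad L=k-\log M,\qquad \theta=2^{-\kappa-h_1-4}.
\]
Let $\mu\colon\F_Q^2\to\zo^L$ be as in Lemma~\ref{lem:shift}, and note that $L/Q\le\theta$. For
$v\in\zo^L$, let $N(v)$ be the number of members of $B$ that begin with $v$. Then
$N(v)\le2^{n_1-L}=2^\kappa M$ and $\Ex N\le M$.

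There is one \emph{bin} for each $L$-bit string. For each $v$, take the members of $B$ that begin
with $v$ in lexicographic order, and deal them cyclically to the $Q^2$ elements $z\in\F_Q^2$. A
string dealt to $z$ goes to the bin $v\oplus\mu(z)$. The number of strings in bin $v'$ is at most
\[
 \sum_z\Bigl(\frac{N(v'\oplus\mu(z))}{Q^2}+1\Bigr)\;=\;\bar N(v')+\frac M4\;\le\;2^{\kappa+1}M .
\]
Call a bin \emph{overfull} if it receives more than $3M/2$ strings. Such a bin has
$\bar N(v')-\Ex N>M/4$. Since $\Ex N^2\le2^\kappa M^2$, Lemma~\ref{lem:shift} and Chebyshev's
inequality show that at most a fraction $16\cdot2^\kappa\theta^2$ of the bins are overfull. So the
set $B'$ of strings in overfull bins satisfies
\[
 |B'|\;\le\;2^L\cdot16\cdot2^\kappa\theta^2\cdot2^{\kappa+1}M
      \;=\;2^{k+2\kappa+5}\theta^2\;\le\;2^{k-h_1-3}.
\]
With $2^{O(\log^3n)}$ queries to $B$, we can find the bin of a string, list the content of a bin,
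and hence decide membership in $B'$.

A string in $B\setminus B'$ is coded by its bin and its index in that bin. This uses
$2^L\cdot3M/2=\tfrac32\,2^k$ codes. To $B'$ we apply the scheme from the proof of
Proposition~\ref{prop:fast}, with parameters $(n_1,\,k-h_1-3)$. Its code length is $k-2$, and it
runs in time $2^{O(\log^3n)}$ with oracle~$B'$.

\medskip\noindent
\emph{Counting.}
The deficient strings, $B\setminus B'$ and $B'$ together use
$2^{k-2}+\tfrac32\,2^k+2^{k-2}=2^{k+1}$ codes. We assign them three consecutive ranges of
$(k+1)$-bit integers. The decompressor performs $2^{O(\log^3n)}$ of the operations of Step~1, so it
runs in time $2^{\,n-k+O(\log^3n)}$. The compressor determines the case deterministically. In the
first and the last case, it then samples descriptions and checks them. Its expected time obeys the
same bound.
\end{proof}

\section{Worst-case compression from a heuristic: Proof of Theorem~\ref{th:minkt}}

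We follow Hirahara's reduction~\cite{Hir18}, with Theorem~\ref{th:main} as the reconstruction. For
each output length $m$, the algorithm obtains either a short program for $x$, or a proof that $x$
has no much shorter one.

\begin{proof}[Proof of Theorem~\ref{th:minkt}]
The \emph{trivial program} for $x$ contains $x$ and has length $n+O(1)$. If $t\ge2^n$, we run all
programs up to this length for $t$ steps. We output the shortest one that prints $x$, or the trivial
program if there is none. Now assume $t<2^n$.

From a program for $x$ that runs in time $t$, together with $n$, $m$ and $s$, one computes $G(x,s)$
in time $\poly(n+t)$. So there is a power of two $t'=\poly(n+t)$, computable from $n$ and $t$, such
that for all $m\le n$ and all seeds $s$,
\begin{equation}\label{e:low}
 \C^{t'}(G(x,s))\;\le\;\C^t(x)+h+O(\log n).
\end{equation}
Since $\log t'=O(n)$, the number $t'$ can be specified with $O(\log n)$ bits.

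Let $H$ be the heuristic, and let $T(s,u)=0$ if and only if $H(u,1^{t'})$ answers \emph{no}. Fewer
than half of the $m$-bit strings have complexity below $m-g(m)$, and $H$ fails on at most a third.
Hence $T$ accepts a random pair with probability less than $5/6$.

For $m=1,2,\dots,n$, we alternate between two experiments until one of them succeeds.
\begin{enumerate}[label=(\alph*),leftmargin=*,itemsep=2pt]
\item Choose a random seed $s$. If $T(s,G(x,s))=0$, go on to the next value of $m$.
\item Sample a description $p$ as in Theorem~\ref{th:main}. If $R^T(p)=x$, stop and output the
      program that contains $p$, $n$, $m$ and $\log t'$, and that runs $R$ with $T$ simulated by~$H$.
\end{enumerate}
If (a) succeeds for all $m\le n$, we output the trivial program.

If (a) succeeds with probability less than $1/16$, then $T$ $\tfrac1{16}$-distinguishes $x$, because
$\tfrac{15}{16}-\tfrac56>\tfrac1{16}$. In that case (b) succeeds with probability $1/\poly(n)$. So
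the expected running time is polynomial. The output always prints $x$ in time $\poly(n+t)$.

Finally we bound its length. The heuristic never errs, so by \eqref{e:low}, a success of (a) for $m$
proves that
\[
 m\;\le\;\C^t(x)+g(n)+h+O(\log n).
\]
Let $m_0$ be the last value for which (a) succeeded, with $m_0=0$ if there is none. Whether it comes
from (b) or is the trivial program, the output has length at most $m_0+h+O(\log n)$. This is at most
$\C^t(x)+g(n)+2h+O(\log n)$, as required.
\end{proof}

\section{Lower bounds}

The first argument below is of the same kind as the lower bound for printing programs
in~\cite{BLvM05}. We include both for completeness.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Suppose that the decompressor makes at most $t$ queries. Run it with the empty oracle on all $2^L$
codes. At most $2^L(t+1)$ strings are queried or printed. If some $x\in\zo^n$ is not among them, all
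runs stay the same for the oracle $\{x\}$, and $x$ has no code. Hence $2^L(t+1)\ge2^n$.

Now suppose that the compressor is deterministic and makes at most $t<2^{k-1}$ queries. Run it on
each $x\in\zo^n$, answering \emph{yes} to every query. Each run ends within $t$ queries, since $x$
and the first $t+1$ queries form a set of size at most $2^k$. As $L<n$, two different strings get
the same code. Let $A$ consist of these two strings and the queries of their runs. Then
$|A|\le2t+2\le2^k$, and the two strings still get the same code relative to $A$. This is a
contradiction.
\end{proof}

\subsection*{Limitations for polynomial time}

\begin{question*}
Are there $(n,k)$-schemes with code length $k+O(\log n)$ and time $2^{n-k}\poly(n)$?
\end{question*}

\noindent
We leave this open. A positive answer would derandomize the decompressor of Goldberg and Sipser in
polynomial time. In our description, all fields except $s'$ take $m+O(\log n)$ bits in total. The
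remaining overhead is therefore the seed length of the weak design.

\begin{thebibliography}{CLMP25}\small

\bibitem[AGHP92]{AGHP92} N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta.
Simple constructions of almost $k$-wise independent random variables.
\emph{Random Structures \& Algorithms}, 3(3), 1992.

\bibitem[BFL01]{BFL01} H.~Buhrman, L.~Fortnow, and S.~Laplante.
Resource-bounded Kolmogorov complexity revisited. \emph{SIAM J. Comput.}, 31(3), 2001.

\bibitem[BFP05]{BFP05} H.~Buhrman, L.~Fortnow, and A.~Pavan.
Some results on derandomization. \emph{Theory Comput. Syst.}, 38(2), 2005.

\bibitem[BLM00]{BLM00} H.~Buhrman, S.~Laplante, and P.~B. Miltersen.
New bounds for the language compression problem. In \emph{CCC}, 2000.

\bibitem[BLvM05]{BLvM05} H.~Buhrman, T.~Lee, and D.~van Melkebeek.
Language compression and pseudorandom generators. \emph{Computational Complexity}, 14(3), 2005.

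\bibitem[BZ19]{BZ19} B.~Bauwens and M.~Zimand.
Universal almost optimal compression and Slepian-Wolf coding in probabilistic polynomial time.
arXiv preprint, 2019.

\bibitem[CLMP25]{CLMP25} J.~Cook, J.~Li, I.~Mertz, and E.~Pyne.
The structure of catalytic space: capturing randomness and time via compression.
In \emph{STOC}, 2025.

\bibitem[GKLO22]{GKLO22} H.~Goldberg, V.~Kabanets, Z.~Lu, and I.~C. Oliveira.
Probabilistic Kolmogorov complexity with applications to average-case complexity.
In \emph{CCC}, 2022.

\bibitem[GS91]{GS91} A.~V. Goldberg and M.~Sipser.
Compression and ranking. \emph{SIAM J. Comput.}, 20(3), 1991.

\bibitem[GS99]{GS99} V.~Guruswami and M.~Sudan.
Improved decoding of Reed--Solomon and algebraic-geometry codes.
\emph{IEEE Trans. Inform. Theory}, 45(6), 1999.

\bibitem[Hir18]{Hir18} S.~Hirahara.
Non-black-box worst-case to average-case reductions within NP. In \emph{FOCS}, 2018. ECCC TR18-138.

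\bibitem[Hir20a]{Hir20a} S.~Hirahara.
Unexpected hardness results for Kolmogorov complexity under uniform reductions.
In \emph{STOC}, 2020.

\bibitem[Hir20b]{Hir20b} S.~Hirahara.
Non-disjoint promise problems from meta-computational view of pseudorandom generator constructions.
In \emph{CCC}, 2020.

\bibitem[Hir20c]{Hir20c} S.~Hirahara.
Characterizing average-case complexity of PH by worst-case meta-complexity.
In \emph{FOCS}, 2020. ECCC TR20-143.

\bibitem[HLN24]{HLN24} S.~Hirahara, Z.~Lu, and M.~Nanashima.
Optimal coding for randomized Kolmogorov complexity and its applications. arXiv:2409.12744, 2024.

\bibitem[NW94]{NW94} N.~Nisan and A.~Wigderson.
Hardness vs randomness. \emph{J. Comput. Syst. Sci.}, 49(2), 1994.

\bibitem[RRV02]{RRV02} R.~Raz, O.~Reingold, and S.~Vadhan.
Extracting all the randomness and reducing the error in Trevisan's extractors.
\emph{J. Comput. Syst. Sci.}, 65(1), 2002.

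\bibitem[RSW98]{RSW98} Y.~Rabani, A.~Sinclair, and R.~Wanka.
Local divergence of Markov chains and the analysis of iterative load-balancing schemes.
In \emph{FOCS}, 1998.

\bibitem[STV01]{STV01} M.~Sudan, L.~Trevisan, and S.~Vadhan.
Pseudorandom generators without the XOR lemma. \emph{J. Comput. Syst. Sci.}, 62(2), 2001.

\bibitem[Tre01]{Tre01} L.~Trevisan.
Extractors and pseudorandom generators. \emph{J. ACM}, 48(4), 2001.

\bibitem[TVZ05]{TVZ05} L.~Trevisan, S.~Vadhan, and D.~Zuckerman.
Compression of samplable sources. \emph{Computational Complexity}, 14(3), 2005.

\end{thebibliography}

\appendix

\section{Proofs of Lemmas~\ref{lem:code} and~\ref{lem:shift}}\label{a:code}

The fields we use are constructed by exhaustive search, in time polynomial in their size. The
decoding procedure is the usual one for this concatenated code, see~\cite{STV01}. It relies on the
following result.

\begin{theorem*}[\cite{GS99}]
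Given $K\ge1$ and a set $Z\subseteq\F_q^2$, one can list deterministically, in time $\poly(q,K)$,
all polynomials of degree at most $K$ whose graph contains more than $\sqrt{K|Z|}$ points of~$Z$.
\end{theorem*}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
For $y\in\F_q$, let $\psi(y)$ be the inner product of $c$ with the first $\lambda$ bits of $y$. This
is a nonzero linear functional. So the functions $\zeta\mapsto(-1)^{\psi(\zeta y)}$, for
$y\in\F_q$, are orthonormal. Let
\[
 Z=\Bigl\{(\xi,y):\ \bigl|\Ex_\zeta W(\xi,\zeta)(-1)^{\psi(\zeta y)}\bigr|\ge\gamma/2\Bigr\}.
\]
By Parseval's identity, $|Z|\le4q/\gamma^2$. If $w$ satisfies the condition of the lemma, then by
\eqref{e:markov}, we have $(\xi,P_w(\xi))\in Z$ for at least $\gamma q/2$ values of $\xi$. Take
$K=n<2^\lambda$. Since
\[
 q\;\ge\;2^{13\lambda+8}\;=\;16\cdot2^\lambda/\gamma^4,
\]
we get $(\gamma q/2)^2>K|Z|$. So $P_w$ appears in the list given by the theorem. We keep the
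polynomials of the form $P_w$ with $w\in\zo^L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shift}]
Fix a nonzero linear functional $\psi\colon\F_Q\to\F_2$, and let
$\mu(\xi,\zeta)=\bigl(\psi(\zeta\xi^j)\bigr)_{0\le j<L}$. For nonzero $y\in\zo^L$ we have
$\langle y,\mu(\xi,\zeta)\rangle=\psi(\zeta P_y(\xi))$, where $P_y$ is now viewed over $\F_Q$.
Therefore
\[
 \Ex_z(-1)^{\langle y,\mu(z)\rangle}=\Pr_\xi[P_y(\xi)=0]\in[0,L/Q].
\]
Passing from $f$ to $\bar f$ multiplies the Fourier coefficient at $y$ by this number, and leaves
the coefficient at $0$ unchanged. The claim follows from Parseval's identity.
\end{proof}

\section{Construction of the design: Proof of Lemma~\ref{lem:design}}\label{a:design}

We construct the sets in consecutive groups. When $r$ sets remain to be constructed, the next group
has $\lceil r/44\rceil$ sets. Thus there are $O(\log(2m))$ groups. Each group has its own part of
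$[d]$, made of $\ell$ rows with $2\ell$ points each, and each set of the group takes one point from
each row. This gives $d=O(\ell^2\log(2m))$. Sets in different groups are disjoint, and contribute
nothing to $e_i$.

Suppose that $S_i$ has $j$ predecessors in its group. If its points are chosen at random, then for
each predecessor $S$,
\[
 \Ex\,2^{|S_i\cap S|}=\Bigl(1+\frac1{2\ell}\Bigr)^{\ell}\le2 .
\]
Hence $\Ex e_i\le j$. We fix the points row by row, never increasing the conditional expectation,
which is a sum of $j$ explicit products. This takes polynomial time and gives $e_i\le j$.

Finally, $j<r/44$, so $44j\le r-1$. Therefore $m-i=r-1-j\ge43j\ge43e_i$. \qed

\end{document}
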